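\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newenvironment{dem}{\noindent {\bf Proof.}}{\hfill $\Box$\\}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hig}{\operatorname{Higgs}}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\Cal}{\mathrm{Cal}}
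\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\sloppy

\title{Algebras with bounded Auslander--Reiten orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We work over an algebraically closed field of characteristic zero. We show that a connected algebra $A$ of finite global dimension is piecewise hereditary of non-Dynkin type if and only if the Auslander--Reiten translates of $A$ in the derived category have their cohomology in a fixed finite interval. The result holds for every smooth and proper differential graded algebra. In particular, a connected smooth and proper Calabi--Yau category of dimension one is the derived category of an elliptic curve.
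\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be a finite dimensional algebra. A recurring problem is to recognise, from homological data, that the representation theory of $A$ comes from a hereditary category. Happel, Reiten and Smal\o\ solved it for quasi-tilted algebras \cite{HRS}: the condition is that the projective modules lie in the left part of $\md A$. Left and right parts were then used to find tilted algebras inside larger ones. For instance, Assem, Castonguay, Lanzilotta and Vargas proved that an algebra which is not quasi-tilted, but whose indecomposable projectives and injectives all lie in one of these two parts, is governed by two products of tilted algebras \cite{ACLV}. In the derived category, the basic result is due to Happel and Zacharia \cite{HZ}: $A$ is piecewise hereditary if and only if the lengths of \emph{all} indecomposable perfect complexes are bounded.

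Our aim is to show that it suffices to look at the orbit of $A$ itself under the Auslander--Reiten translation $\tau$ of the derived category, and that any bound will do. The necessity of such a bound, outside Dynkin type, is classical, and $\tau$-orbits were used in \cite{FOS} to prove that certain Nakayama algebras are not piecewise hereditary. We prove the converse. The base field is algebraically closed of characteristic zero.

\medskip
\noindent\textbf{Theorem A} {\it Let $A$ be a connected finite dimensional algebra of finite global dimension. The following conditions are equivalent.
\begin{itemize}
\item[(a)] $A$ is piecewise hereditary and is not derived equivalent to a Dynkin quiver.
\item[(b)] There exists $C$ such that $H^j(\tau^nA)=0$ for all $n\in\ZZ$ and all $|j|>C$.
\item[(c)] The Auslander--Reiten orbit of each simple module over the repetitive algebra $\widehat A$ is supported on finitely many vertices.
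\end{itemize}}
\medskip

The proof never uses the module category of $A$, and it applies to smooth and proper differential graded (dg) algebras. In that setting no bounded $t$-structure is given in advance. Hereditary categories with Serre duality were classified, under finiteness conditions, by Happel \cite{H2}, Reiten and Van den Bergh \cite{RV} and van Roosmalen \cite{R1,R2}, and the difficulty is to produce one. Kikuta, Ouchi and Takahashi did so for Serre dimension less than one, assuming that a Gepner type stability condition exists \cite{KOT}. Kuznetsov asked for a classification of Calabi--Yau subcategories of dimensions zero and one in derived categories of smooth projective varieties \cite{Ku}. Brav, Gao and Wang settled dimension zero for all smooth and proper categories \cite{BGW}. Our second theorem contains the case of dimension one, in the same generality.

\medskip
\noindent\textbf{Theorem B} {\it Let $A$ be a connected smooth and proper dg algebra. Condition {\rm (b)} holds if and only if $\per A$ is triangle equivalent to the bounded derived category of a finite acyclic non-Dynkin quiver or of a weighted projective curve. In particular:
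\begin{itemize}
\item[(i)] if $\per A$ is Calabi--Yau of dimension one, then it is the derived category of an elliptic curve;
\item[(ii)] if $\per A$ is fractionally Calabi--Yau of dimension one, then it is the derived category of an elliptic curve or of a tubular weighted projective line.
\end{itemize}}
\medskip

Condition (b) easily yields a $\tau$-stable left part and right part in the derived category of \emph{all} modules. The truncations of a perfect complex may then have infinite dimensional cohomology. We measure this defect by a residue, modelled on Tate's \cite{Ta}, and prove that it does not occur for a suitable choice of the two parts. One ingredient is an analogue of Laumon's theorem that the nilpotent cone is isotropic \cite{La}. Its proof adapts the cyclotomic Frobenius argument of \cite{BGW} to a trace twisted by $\tau^{-1}$.

Section 1 collects preliminaries. Residues are defined in section 2, and section 3 gives two conditions for their vanishing. The left and right parts are constructed in section 4. Section 5 contains the main finiteness result, from which Theorems A and B are deduced in section 6.

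\section{Preliminaries}

\subsection{Notation}
We fix an algebraically closed field $k$ of characteristic zero and write $D=\Hom_k(-,k)$. The letter $A$ denotes a smooth and proper dg $k$-algebra: $A$ is perfect over $A^e=A\otimes A^{op}$ and has finite dimensional total cohomology. Modules are left modules, tensor products are derived, and triangulated categories carry their dg enhancements. A complex is \emph{$d$-connective} if its homology vanishes in homological degrees less than $d$.

Let $\cD$ be the derived category of dg $A$-modules with cohomology of countable dimension, and let $\cT=\per A$. The objects of $\cT$ are called \emph{compact}. They are exactly the objects with finite dimensional total cohomology, and $\cT$ has a strong generator. If $A$ is a finite dimensional algebra of finite global dimension, then $\cT=D^b(\md A)$. We call $A$ \emph{connected} if $\cT$ is non-zero and is not a product of two non-zero triangulated categories.

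The bimodule $\Theta=\RHom_{A^e}(A,A^e)[1]$ is perfect and invertible, and $\theta=\Theta\otimes_A-$ is inverse to $\tau=DA[-1]\otimes_A-$, see \cite{S1}. We say that $A$ is \emph{$\tau$-bounded} if it satisfies condition (b) of Theorem A. Equivalently, for all $X,Y\in\cT$, the groups $\Hom(\theta^nX,Y[j])$ vanish for $|j|$ larger than a constant independent of $n\in\ZZ$.

\subsection{Traces}
The identity of $A$ defines a class $\omega\in\HH_1(A,\Theta)\cong\Hom_{A^e}(A,A)$. For $X\in\cT$, a morphism $\xi:\theta X\to X[1]$ is the same as a bimodule morphism $\Theta\to\End_k(X)[1]$. We let $\tr_X(\xi)$ be the supertrace of $\xi_*\omega\in\HH_0(A,\End_kX)$. For $h:X\to X'$ in $\cT$ and $\xi:\theta X'\to X[1]$, we have $\tr_X(\xi\circ\theta h)=\tr_{X'}(h[1]\circ\xi)$. Since $\RHom_A(\theta X,N)[1]\cong DX\otimes_AN$, composition followed by $\tr_X$ gives Serre duality
\begin{equation}\label{serre}
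\Hom(N,X[1])\cong D\Hom(\theta X,N)\qquad(X\in\cT,\ N\in\cD).
\end{equation}
By the Riemann--Roch theorem of \cite{S2}, the Euler form $\chi$ of $\cT$ has rank at most $n_A=\dim\HH_0(A)<\infty$.

\subsection{Hereditary categories}
A \emph{tube} is the category of finite dimensional nilpotent representations of an oriented cycle. It is \emph{homogeneous} if the cycle is a loop. The bounded derived category of a tube has no strong generator, since Loewy lengths are unbounded. By the category of coherent sheaves on a \emph{weighted projective curve} we mean that of coherent modules over a sheaf of hereditary orders on a smooth projective curve.

\begin{thm}[\cite{R2}]\label{vR}
Let $\cK$ be an indecomposable Ext-finite hereditary abelian category with Serre duality whose Euler form has finite rank. Then $\cK$ is derived equivalent to a tube, to the representations of a finite acyclic quiver, or to the coherent sheaves on a weighted projective curve.
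\end{thm}

In the last two cases $D^b(\cK)$ is saturated \cite{RV}, so that any exact functor $D^b(\cK)\to\cT$ has both adjoints \cite{BK}.

\section{Residues: definition and first properties}

Let $\cG=\cD/\cT$ be the Verdier quotient. Its morphisms are called \emph{germs}, and a germ \emph{lifts} if it comes from a morphism of $\cD$. A morphism of $\cD$ is \emph{small} if it factors through a compact object, that is, if its germ is zero. Put
$$\Hom_c(N,N')=\varinjlim_{X\to N',\ X\in\cT}\Hom(N,X).$$
The calculus of fractions gives a long exact sequence
\begin{equation}\label{les}
\Hom_c(N,N')\to\Hom(N,N')\to\cG(N,N')\xrightarrow{\partial}\Hom_c(N,N'[1])\to\Hom(N,N'[1]).
\end{equation}

\begin{defn}
Let $\varphi\in\cG(\theta N,N)$. Represent $\partial\varphi$ by morphisms $\xi:\theta N\to X[1]$ and $x:X\to N$, with $X$ compact. The \emph{residue} of $\varphi$ is $\res\varphi=\tr_X(\xi\circ\theta x)$.
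\end{defn}

The residue is well defined by the naturality of the trace, and it vanishes on germs which lift. For germs $a:\theta N\to N'$ and $b:N'\to N$, we have
\begin{equation}\label{cyc}
\res(b\circ a)=\res(a\circ\theta b).
\end{equation}
Indeed, this is clear if $b$ lifts, and a general $b$ is a fraction of such germs. We extend the residue to the idempotent completion of $\cG$ in the obvious way.

Let $\cC$ be a pretriangulated dg category with an autoequivalence $\theta$. We denote by $\Hig(\cC)$ the pretriangulated category of pairs $(X,\varphi:\theta X\to X)$. The morphism complex from $(X,\varphi)$ to $(Y,\psi)$ is the fibre of the map $f\mapsto f\varphi-\psi\,\theta f$ from $\RHom(X,Y)$ to $\RHom(\theta X,Y)$. Thus a morphism $X\to Y$ which commutes with $\varphi$ and $\psi$ in the homotopy category comes from $\Hig(\cC)$. The morphisms of $\Hig(\cC)$ whose underlying morphism vanishes form an ideal $\mathfrak J$ of square zero. The map $\varphi$ underlies a natural transformation $\eta:\theta(X,\varphi)\to(X,\varphi)$. We write $\varphi^r=\varphi\circ\theta\varphi\circ\cdots\circ\theta^{r-1}\varphi$, and $\Nil(\cC)$ for the full subcategory of pairs with $\varphi^r=0$ for some $r$.

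\begin{lem}\label{nil}
$\Nil(\cC)$ is the thick subcategory generated by the pairs $(X,0)$. In $\Hig(\cC)/\Nil(\cC)$, the transformation $\eta$ is invertible and every morphism has the form $a\eta^{-r}$ with $a$ in $\Hig(\cC)$.
\end{lem}

\begin{dem}
Nilpotent pairs are closed under cones and summands. The cone of $\eta$ is $(\operatorname{cone}\varphi,0)$. If $\varphi^r=0$, then $\eta^r\in\mathfrak J$ and $\eta^{2r}=0$, so that $(X,\varphi)$ is a summand of the cone of $\eta^{2r}$. This proves the first claim. It also shows that some power of $\eta$ factors through any given morphism with nilpotent cone, whence the second.
\end{dem}

Let $\Pi$ be the tensor algebra of $\Theta$ over $A$, that is, Keller's $2$-Calabi--Yau completion \cite{Ke}. Let $\cB$ be an idempotent complete pretriangulated dg category. Since $A$ is smooth and proper, an object of the Morita tensor product $\cT\otimes\cB$ is an object of $\cB$ with an action of $A$. Hence an object $(X,\varphi)$ of $\Hig(\cT\otimes\cB)$ is an object of $\cB$ with an action of $\Pi$. We define $\ell(X,\varphi)$ as the image of $\omega$ under
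$$\HH_1(A,\Theta)\to\HH_1(\Pi)\to\HH_1(\RHom_\cB(X,X))\to\HH_1(\cB).$$
The action functor and the Chern character extend $\ell$ to a map $K(\Hig(\cT\otimes\cB))\to\HH(\cB)[-1]$ which is natural in $\cB$. Here $K$ is non-connective $K$-theory.

Let $\cD(k)$ be the category of complexes of countable dimension, and let $\Cal$ be the idempotent completion of $\cD(k)/\per k$. Let $\delta:\HH_1(\Cal)\to\HH_0(k)=k$ be the boundary map of the localisation sequence. An object of $\Hig(\cG)$ defines one of $\Hig(\cT\otimes\Cal)$.

\begin{lem}\label{add}
Up to a universal sign, $\res\varphi=\delta\ell(N,\varphi)$. In particular, the residue is additive on the triangles of $\Hig(\cG)$.
\end{lem}

\begin{dem}
Consider the triangle of $A$-bimodules
$$N\otimes DN\to\End_k(N)\to\RHom_{\Cal}(N,N).$$
Its first term is the filtered homotopy colimit of the $\Hom_k(N,X)$, with $X\to N$ compact. As $\Theta$ is perfect, the functor $\RHom_{A^e}(\Theta,-)$ turns this triangle into the sequence (\ref{les}) for the pair $(\theta N,N)$. So $\res\varphi$ is the supertrace of the boundary of $\varphi_*\omega$, which lies in $\HH_0(A,N\otimes DN)$. Now the action of $A$ on $N$ maps the sequence $\HH(A,-)$ of this triangle to the localisation sequence of $\per k\to\cD(k)\to\Cal$. On the first terms, this map is the supertrace.
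\end{dem}

\section{The vanishing of residues}

From now on and until the end of section 5, the algebra $A$ is $\tau$-bounded. The dg algebra $K$ and the use of the Frobenius in the next proof follow the proof of \cite[Theorem 1.3]{BGW}.

\begin{prop}\label{laurent}
Let $B=k[z,z^{-1}]$ and $(X,\varphi)\in\Nil(\cT\otimes\per B)$. Then $\ell(X,\varphi)=0$ in $\HH_1(B)=B\,dz$.
\end{prop}

\begin{dem}
Choose $r\geq1$ and a null-homotopy of $\varphi^r$. Let $\Pi'$ be the tensor algebra of $\Theta\oplus\Theta^{\otimes r}[1]$ over $A$, where the differential sends the second summand identically to $\Theta^{\otimes r}$. Give the two summands the weights $1$ and $r$. The action of $\Pi$ on $X$ extends to $\Pi'$.

\emph{Step 1: spreading out.} Say that a bimodule has \emph{level at least $s$} if it is obtained from the $A^e[j]$, $j\geq s$, by finitely many extensions and summands. Choose $c$ such that $A$ is $(-c)$-connective and has level at least $-c$. A tensor product over $A$ of bimodules of levels at least $s$ and $s'$ has level at least $s+s'-c$. An $s$-connective perfect bimodule $P\cong A\otimes_AP\otimes_AA$ has level at least $s-2c$. Since $A$ is $\tau$-bounded, there is therefore an $n_0$ such that $\Theta^{\otimes n_0}$ has level at least $c-n_0/4r$.

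By \cite{To}, $A$ is defined, as a smooth and proper dg algebra, over a finitely generated subring $\Lambda$ of $k$. After enlarging $\Lambda$, we may assume that the cohomology of $A$ is free over $\Lambda$. We may also assume that $X$, $\varphi$, the null-homotopy and the bounds on the levels of $A$, $\Theta,\ldots,\Theta^{\otimes n_0}$ are defined over $\Lambda$. Then, after any base change from $\Lambda$, the bimodule $\Theta^{\otimes n}$ has level at least $-n/4r-c_1$. Here and below, the constants $c_i$ depend neither on $n$ nor on the base change.

\emph{Step 2: connectivity.} Let $K=\ZZ\langle x,h\rangle$, where $x$ has degree $0$ and weight $1$, $h$ has homological degree $1$ and weight $r$, and $dh=x^r$. The part of weight $n$ of $\Pi'$ is $\Theta^{\otimes n}\otimes_\ZZ K_n$. For $m\geq r$, the cone of the right multiplication $x:K_{m-1}\to K_m$ is $K_{m-r}[1]$. The right multiplication $x^r:K_{n-r}\to K_n$ is null-homotopic. So, for $n\geq2r$, the complex $K_n$ is a summand of an iterated extension of the $K_m[1]$ with $n-2r<m\leq n-r$. By induction, $K_n$ is $\lfloor n/2r\rfloor$-connective. Hence $\Pi'_n$ is $(n/4r-c_2)$-connective.

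As a bimodule over itself, $\Pi'$ is an iterated extension of the three bimodules $\Pi'\otimes_AP\otimes_A\Pi'$, where $P$ is $A$, $\Theta[1]$ or $\Theta^{\otimes r}[2]$. Consequently, the part $\HH(\Pi')_n$ of weight $n$ is $(n/4r-c_3)$-connective.

\emph{Step 3: reduction modulo $p$.} Assume that $\ell(X,\varphi)\neq0$. Localise $\Lambda$ so that it is smooth over $\ZZ$ and some coefficient of $\ell(X,\varphi)$ is invertible. For every large prime $p$, there is a homomorphism from $\Lambda$ to the ring $O$ of Witt vectors of a finite field $F$ of characteristic $p$.

The $\THH(O)$-module $\THH(A_O,\Theta)$ is $(-c_4)$-connective, because $\THH(A_O,A_O^e)=\THH(O)\otimes_OA_O$. Its base change to $O$ is $\HH(A_O/O,\Theta)$. After $p$-completion, the fibre of $\THH(O)\to O$ is $(2p-1)$-connective \cite{LM}. So, for $p$ large, the class $\omega$ over $F$ lifts to $\THH_1(A_F,\Theta)$. It thus defines a class $\widetilde\omega$ of weight $1$ in $\THH_1(\Pi'_F)$.

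The action on $X$ induces a map of cyclotomic spectra $\THH(\Pi'_F)\to\THH(B_F)$, where $B_F=F[z,z^{-1}]$, see \cite{BM}. It sends $\widetilde\omega$ to the non-zero class $\ell(X,\varphi)\in\THH_1(B_F)=B_F\,dz$. The cyclotomic Frobenius sends the part of weight $1$ into the Tate construction of the part of weight $p$ \cite[Appendix A]{AMMN}. For $p$ large, $\HH(\Pi'_F/F)_p$ is $2$-connective by Step 2, whereas $\HH(B_F/F)$ has no homology above degree $1$. The $C_p$-equivariant map between them is then null. Therefore $\ell(X,\varphi)$ is killed by
$$\THH_1(B_F)\to\pi_1\THH(B_F)^{tC_p}\to\pi_1\HH(B_F/F)^{tC_p}.$$
But this map is injective. Indeed, $\THH(B_F)=\THH(F)\otimes\Sigma^\infty_+LS^1$, and on the second factor the Frobenius is given by $p$-fold covers of loops \cite[IV.3]{NS}. So $az^n\,dz/z$ is sent to the class of $a^pz^{pn}\,dz/z$. The latter lies in a summand on which $C_p$ acts trivially, and such a summand embeds in its Tate construction. This contradiction ends the proof.
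\end{dem}

\begin{cor}\label{nilres}
The residue vanishes on $\Nil(\cG)$.
\end{cor}

\begin{dem}
Put $\cN=\Nil(\cT)$. For any $\cB$, the functor $\cN\otimes\cB\to\Hig(\cT\otimes\cB)$ is fully faithful, by the description of the morphism complexes. Its image is $\Nil(\cT\otimes\cB)$, by \ref{nil}. So $\ell$ restricts to a natural transformation $K(\cN\otimes-)\to\HH(-)[-1]$ of localising invariants. By \ref{add} and the naturality of boundary maps, the residue on $\Nil(\cG)$ factors through $\ell:K_{-1}(\cN)\to\HH_0(k)$.

For any localising invariant $E$, the Mayer--Vietoris sequence of the projective line gives a natural surjection $E_0(\per B)\to E_{-1}(\per k)$. This is Bass' fundamental theorem, as proved in \cite[\S6]{TT}. Since $\ell$ vanishes on $K_0(\cN\otimes\per B)$ by \ref{laurent}, it vanishes on $K_{-1}(\cN)$.
\end{dem}

We next show that $\res\varphi$ also vanishes when the high powers of $\varphi$ have compatible lifts.

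\begin{prop}\label{powers}
Let $\varphi\in\cG(\theta N,N)$. Assume that the germs $\varphi^a$, for $6\leq a\leq30$, have lifts $f_a:\theta^aN\to N$ such that $f_a\circ\theta^af_b=f_{a+b}$ whenever $a+b\leq30$. Then $\res\varphi=0$.
\end{prop}

\begin{dem}
Let $\widetilde N=\bigoplus_{i=0}^5\theta^iN$. We make it an object of $\Hig(\cD)$ by using the identities of $\theta N,\ldots,\theta^5N$ and the morphism $f_6:\theta^6N\to N$. Let $g:\theta^{12}\widetilde N\to\widetilde N$ have the entries
$$\tfrac16\,\theta^if_{12+j-i}:\theta^{12+j}N\to\theta^iN.$$
The relations between the $f_a$ show that $g$ commutes with the structure maps, and that $g\circ\theta^{12}g=g\circ\eta^{12}$ in $\cD$. Regard $g$ as a morphism of $\Hig(\cD)$. In $\Hig(\cD)/\Nil(\cD)$, the endomorphism $g\eta^{-12}$ is idempotent modulo the square zero ideal induced by $\mathfrak J$. It is therefore congruent to an idempotent $\pi$.

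Let $s$ be the shift of $k^{(\mathbb N)}$. The functor $-\otimes k^{(\mathbb N)}$ preserves $\Nil(\cD)$, so it acts on the quotient. The cone of the endomorphism $(1-\pi)\otimes1+\pi\otimes s$ of $\widetilde N\otimes k^{(\mathbb N)}$ is an image of $\pi$. Hence this image is represented by an object $N^\sharp$ of $\Hig(\cD)$, whose residue is zero.

On the other hand, let $p:\widetilde N\to N$ be the germ with components $\varphi^i$, and $q:\theta^{12}N\to\widetilde N$ the germ with components $\frac16\theta^i(\varphi^{12-i})$. They commute with the structure maps, and $pq=\varphi^{12}$ and $q\circ\theta^{12}p=g$ in $\cG$. So, in $\Hig(\cG)/\Nil(\cG)$, the idempotent $q(pq)^{-1}p$ has image $(N,\varphi)$ and is congruent to $\pi$. Thus $(N,\varphi)\cong N^\sharp$ in this quotient. The statement now follows from \ref{add} and \ref{nilres}.
\end{dem}

\section{The left and the right parts of the derived category}

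Fix a compact object $G$ such that the $\theta^nG$, $n\in\ZZ$, generate $\cT$ as a thick subcategory. The \emph{right part} $\cR$ is the smallest subcategory of $\cD$ which contains these objects and is closed under $[1]$, extensions and countable sums. The \emph{left part} is $\cL=\{N\mid\Hom(\cR,N)=0\}$. Both are stable under $\theta^{\pm1}$. They form a $t$-structure \cite{AJS}, so each $N$ lies in a functorial triangle
$$N_\rho\to N\to N_\lambda\to N_\rho[1]\qquad(N_\rho\in\cR,\ N_\lambda\in\cL).$$
The objects of $\cR$ are homotopy colimits of iterated extensions of sums of the $\theta^nG[j]$, $j\geq0$, see \cite[Appendix 2]{KN}. Hence any morphism from a compact object to an object of $\cR$ factors through $\cR^c=\cR\cap\cT$. We denote by $\cW$ the class of direct summands of the objects $Y_\rho$, with $Y\in\cT$.

\begin{lem}\label{basic}
Let $Y\in\cT$, $u\in\cR^c$ and $W\in\cW$.
\begin{itemize}
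\item[(a)] For $j$ large, $Y[j]\in\cR$ and $Y[-j],W[-j]\in\cL$. The cohomology of $W$ is bounded.
\item[(b)] $\Hom(\cL,u[1])=0$. In particular, if $Y_\rho$ is compact, then $Y\cong Y_\rho\oplus Y_\lambda$.
\item[(c)] $\theta^{\pm1}W\in\cW$, and $(W[j])_\rho\in\cW$ for $j\leq0$.
\item[(d)] $\Hom(u,W)$ and $\Hom(u,W[1])$ are finite dimensional.
\end{itemize}
\end{lem}

\begin{dem}
(a) The first claim on $Y$ holds because the $\theta^nG$ generate $\cT$, and the second because $A$ is $\tau$-bounded. Truncation preserves $\cL[j]$ for $j\geq0$, which gives the claim on $W$. The objects of $\cR$ have cohomology bounded above, as the $\theta^nG$ do uniformly. Those of $\cL$ have cohomology bounded below, because $A[j]\in\cR$ for some $j$. Now use the triangle defining $Y_\rho$.

(b) This follows from (\ref{serre}) and $\theta u\in\cR$.

(c) We have $\theta(Y_\rho)=(\theta Y)_\rho$, and $(Y_\rho[j])_\rho=(Y[j])_\rho$ for $j\leq0$.

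(d) For $j=0,1$, the map $\Hom(u,Y_\rho[j])\to\Hom(u,Y[j])$ is injective.
\end{dem}

\begin{lem}\label{dual}
Let $W,W'\in\cW$ and $N\in\cR$.
\begin{itemize}
\item[(a)] The trace gives an isomorphism $\Hom(N,W)\cong D\Hom_c(\theta W,N[1])$, under which $b$ takes the value $\res(ba)$ on $\partial a$. Thus a germ $a:\theta W\to N$ lifts if and only if $\res(ba)=0$ for all $b\in\Hom(N,W)$. If $W=Y_\rho$, then $\Hom_c(\theta W,N[1])\cong\Hom(\theta Y,N[1])$.
\item[(b)] The small morphisms $W\to W'$, and the small morphisms $W\to W'[1]$, form finite dimensional spaces.
\item[(c)] The pairing $\cG(\theta W,W')\times\cG(W',W)\to k$, $(a,b)\mapsto\res(ba)$, is non-degenerate.
\end{itemize}
\end{lem}

\begin{dem}
We may assume that $W=Y_\rho$ and $W'=Y'_\rho$.

(a) For $u\in\cR^c$, we have $\Hom(\theta Y,u[1])\cong\Hom(\theta W,u[1])$ by \ref{basic}(b). Take the colimit over the morphisms $u\to N$. We get $\Hom_c(\theta W,N[1])\cong\Hom(\theta Y,N[1])$, and the dual of this space is $\Hom(N,Y)=\Hom(N,W)$.

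(b) Let $j\in\{0,1\}$. A small morphism $W\to W'[j]$ factors through some $u[j]$ with $u\in\cR^c$, so it extends to $Y$ by \ref{basic}(b). Its image under the injection $\Hom(W,W'[j])\to\Hom(W,Y'[j])$ therefore comes from the finite dimensional space $\Hom(Y,Y'[j])$.

(c) By (\ref{cyc}), it suffices to prove that a germ $a$ orthogonal to all $b$ is zero. By (a), it lifts to some $a:\theta W\to W'$. Applying (a) to $\tau W'$ and $W$, we regard $a$ as a linear form on $\Hom_c(W',W[1])$. It vanishes on the image of $\partial$, which is the kernel of
$$\Hom_c(W',W[1])\to\Hom(W',W[1])\subseteq\Hom(W',Y[1])=D\Hom(\theta Y,W').$$
This map has finite rank by (b). So the linear form is given by a morphism $\theta Y\to W'$. Then $a$ is the restriction of this morphism to $\theta W$, and is small.
\end{dem}

By \ref{dual}(a), $\Hom(N,W)$ is the inverse limit of the finite dimensional spaces $\Hom(u,W)$, taken over the morphisms $u\to N$ with $u\in\cR^c$. In particular, $\End W$ is a pseudocompact algebra \cite{Ga}, and its continuous dual is $\Hom_c(\theta W,W[1])$. Its simple discrete modules are finite dimensional. They correspond to the isomorphism classes of summands of $W$ with local endomorphism ring.

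We shall often use the following remark. If $V$ is a finite dimensional left or right $\End W$-module, then only finitely many isomorphism classes of such summands have an idempotent acting non-trivially on $V$.

\section{The compactness of truncations}

This section is devoted to the following theorem.

\begin{thm}\label{key}
Let $v\to Z\to u\to v[1]$ be a triangle in $\cT$, with $v\in\cL$ and $u\in\cR$. Then $Z_\rho$ is compact.
\end{thm}

We assume that $Z_\rho$ is not compact, and reach a contradiction in five lemmas.

\begin{lem}\label{germ}
There exist a direct summand $\g$ of $Z_\rho$ in the idempotent completion of $\cG$, and an isomorphism $t:\theta\g\to\g$, with the following properties. For $W\in\cW$, put $M(W)=\cG(\g,W)$ and $M^\vee(W)=\cG(W,\g)$.
\begin{itemize}
\item[(a)] $\End\g=k$ and $\res t=1$.
\item[(b)] The composition $M^\vee(W)\times M(W)\to k$ is non-degenerate.
\item[(c)] For $W,W'\in\cW$ and $\mu\in M^\vee(W')$, the vectors $m\in M(W)$ such that $\mu bm=0$ for all $b\in\Hom(W,W')$ form a subspace of finite codimension.
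\item[(d)] $M(W)$ is infinite dimensional for some $W\in\cW$.
\end{itemize}
\end{lem}

\begin{dem}
Let $W\in\cW$. A morphism $v\to W[1]$ factors through $\cR^c[1]$, so it is zero by \ref{basic}(b). Hence $\Hom(Z,W[1])$ is finite dimensional, by \ref{basic}(d). By \ref{dual}(a), both $\Hom_c(Z_\rho,W[1])$ and $\Hom(W,Z_\rho)$ are then finite dimensional, for all $W\in\cW$. It follows from (\ref{les}) that $\cG(Z_\rho,Z_\rho)$ is finite dimensional. So, in the idempotent completion, $Z_\rho$ is a finite sum of objects with local endomorphism rings.

The cohomology of $Z_\rho$ is bounded and infinite dimensional. Thus $\Hom(Z_\rho,Y)=\Hom(Z_\rho,Y_\rho)$ is infinite dimensional for some shift $Y$ of $DA$. By \ref{dual}(b), so is $\cG(Z_\rho,Y_\rho)$. We choose an indecomposable summand $\g$ satisfying (d).

By \ref{dual}(c), there is a germ $t:\theta\g\to\g$ such that $b\mapsto\res(bt)$ is the augmentation $\End\g\to k$. Then $\res t=1$, and $bt=0$ for all $b\in\rad\End\g$. By \ref{nilres}, we have $t\circ\theta t\neq0$. So \ref{dual}(c) gives $\psi:\g\to\theta\g$ with $\psi t\circ\theta t\neq0$. Therefore $\psi t$ does not lie in the radical of $\End\theta\g$, and $t$ is an isomorphism. It follows that $\rad\End\g=0$. This proves (a), and (b) follows from \ref{dual}(c).

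Finally, view $\mu$ as a germ $W'\to Z_\rho$. It is represented by a morphism from $W'$ to the cone of some $u'\to Z_\rho$, with $u'\in\cR^c$. This cone is $Z'_\rho$, where $Z'$ is the cone of $u'\to Z$. Since $Z'$ is an extension of $u'[1]$ by $Z$, the first paragraph shows that $\Hom(W,Z'_\rho)$ is finite dimensional. So the germs $\mu b$ span a finite dimensional space, which proves (c).
\end{dem}

For $m\in M(W)$ and $\mu\in M^\vee(W)$, we put
$$\sigma m=\theta m\circ t^{-1}\in M(\theta W),\qquad\sigma\mu=t\circ\theta\mu\in M^\vee(\theta W).$$
Then $\sigma$ is bijective and $(\sigma\mu)(\sigma m)=\mu m$. By (\ref{cyc}), we also have
\begin{equation}\label{rankone}
\res(m\circ\sigma\mu)=\mu m.
\end{equation}
For $m\in M(W)$ and $m'\in M(W')$, we write $m\leadsto m'$ if $m'=bm$ for some morphism $b:W\to W'$ of $\cD$. This relation is transitive and is invariant under $\sigma^{\pm1}$.

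\begin{lem}\label{total}
Let $m\in M(W)$ and $m'\in M(W')$ be such that $\sigma m'\not\leadsto m$. Then there exists $\mu\in M^\vee(W)$ such that $\mu m=1$ and the germ $m'\mu:W\to W'$ lifts. In particular, $m\leadsto m'$.
\end{lem}

\begin{dem}
The germ $m'\mu$ lifts if and only if $\partial(\sigma m'\circ\sigma\mu)=0$ in $\Hom_c(\theta W,\theta W'[1])$. Suppose that $\mu m=0$ for all such $\mu$. Then the linear form $\mu\mapsto\mu m$ factors through $\Hom_c(\theta W,\theta W'[1])$. By \ref{dual}(a) and (\ref{rankone}), there exists $b:\theta W'\to W$ with $\mu m=\mu b\,\sigma m'$ for all $\mu$. Then $m=b\,\sigma m'$ by \ref{germ}(b), contrary to the hypothesis.
\end{dem}

We now fix $W$ with $M(W)$ infinite dimensional, and put $E=\End W$. Each non-zero $m\in M(W)$ is of at least one of the following types:
\begin{itemize}
\item[(I)] $m\not\leadsto\sigma^2m$;
\item[(II)] $m\leadsto\sigma^2m$ and $\sigma^2m\leadsto m$;
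\item[(III)] $\sigma^2m\not\leadsto m$.
\end{itemize}
Call a type \emph{abundant} if it is represented in every subspace of finite codimension of $M(W)$. One of the three types must be abundant. Hence the next three lemmas complete the proof of Theorem \ref{key}.

\begin{lem}
Type {\rm(I)} is not abundant.
\end{lem}

\begin{dem}
Let $m$ be of type (I). Then $\sigma m\not\leadsto\sigma^2m$ and $\sigma m\not\leadsto\sigma^3m$. By \ref{total}, there exists $\mu$ with $\mu m=1$ such that $m\circ\sigma^2\mu$ lifts, and moreover $\sigma^3m\leadsto m$. Hence $\sigma^sm\leadsto m$ for all $s\geq2$.

Assume that type (I) is abundant. We can then choose such pairs $(m_i,\mu_i)$, for $i\geq1$, with $\mu_im_j=0$ for $i<j$. Let $e_i:\theta^2W\to W$ lift $m_i\circ\sigma^2\mu_i$. By \ref{dual}(a) and (b), there exists $u_0\in\cR^c$ with the following property: a small morphism $\theta^4W\to\theta^{-s}W$, with $0\leq s\leq26$, is zero as soon as it kills all morphisms $u_0\to\theta^4W$.

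The linear maps $\Hom(u_0,\theta^2e_i)$ lie in a finite dimensional space, by \ref{basic}(d). So some finite combination $e=e_i+\sum_{j>i}\alpha_je_j$ satisfies $\Hom(u_0,\theta^2e)=0$. Put $m=m_i$, $\mu=\mu_i$ and $f=e_i\circ\theta^2e$. Then $f:\theta^4W\to W$ lifts $m\circ\sigma^4\mu$ and kills all morphisms from $u_0$.

Let $\varphi=m\circ\sigma\mu$, so that $\varphi^a=m\circ\sigma^a\mu$. For $6\leq a\leq30$, choose $b_a:\theta^{a-4}W\to W$ with $b_a\sigma^{a-4}m=m$. Then $f_a=b_a\circ\theta^{a-4}f$ lifts $\varphi^a$. For $a+b\leq30$, the difference $f_a\circ\theta^af_b-f_{a+b}$ is small and kills all morphisms from $\theta^{a+b-4}u_0$. It is therefore zero. Now \ref{powers} gives $\res\varphi=0$, whereas $\res\varphi=1$ by (\ref{rankone}).
\end{dem}

\begin{lem}
Type {\rm(II)} is not abundant.
\end{lem}

\begin{dem}
Let $W'\in\cW$ have a local endomorphism ring. Call $W'$ a \emph{label} of $m$ if $\Hom(W,W')m\neq\rad(W,W')m$. The annihilator of $m$ in $E$ is closed, being the orthogonal of the classes $\partial(m\circ\sigma\mu)$. So $Em$ is a pseudocompact module. The labels of $m$ are the summands of $W$ which correspond to the simple quotients of $Em$. In particular, every non-zero $m$ has a label.

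The labels of $m$ depend only on the class of all $m'$ with $m\leadsto m'$. If $m$ is of type (II), they are therefore stable under $\theta^{\pm2}$. Now every non-zero object of $\cR$ receives a non-zero morphism from some $\theta^nG[j]$, with $j\geq0$. Hence $m$ has a label $W'$ such that $\Hom((G\oplus\theta G)[j],W')\neq0$ for some $j\geq0$. By \ref{basic}(a) and (d), the summands of $W$ with this property form a finite set $\Sigma$, up to isomorphism.

Assume that type (II) is abundant. We choose inductively vectors $m_i$ of type (II) and germs $\mu_i\in M^\vee(W)$ as follows. Using \ref{germ}(b) and (c), we take $m_i$ such that
\begin{itemize}
\item[(1)] $\Hom(W,W')m_i=0$ for every $W'\in\Sigma$ with $M(W')$ finite dimensional;
\item[(2)] $\mu_lm_i=0$ and $\mu_lb\,\sigma^{-2}m_i=0$ for all $l<i$ and all $b:\theta^{-2}W\to W$.
\end{itemize}
We then pick a label of $m_i$ in $\Sigma$, a surjection $Em_i\to L_i$ onto the corresponding simple module, and a linear form on $L_i$ taking the value $1$ on the image of $m_i$. The resulting linear form on $E$ is continuous and kills the annihilator of $m_i$. So it can be written as $b\mapsto\mu_ibm_i$, and this defines $\mu_i$.

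Passing to a subsequence, we may assume that all the chosen labels are equal to one object $W'$, with simple module $L$. By (1), $M(W')$ is infinite dimensional. The forms $b\mapsto\mu_ibm_i$ factor through $\End_kL$, so they are linearly dependent. By \ref{dual}(a), some non-trivial finite combination $\sum\alpha_jm_j\circ\sigma\mu_j$ lifts to a morphism $y:\theta W\to W$. Let $i$ be least with $\alpha_i\neq0$. Choose $x:\theta^{-2}W\to W$ with $x\,\sigma^{-2}m_i=m_i$, and put
$$w=x\circ\theta^{-2}(y\circ\theta y)\in E.$$
By (2), we have $\mu_iwm_i=\alpha_i^2\neq0$. Thus $w$ acts non-trivially on $L$, and some automorphism of $W'$ factors through $w$. But the germ of $w$ factors through a finite sum of copies of $\g$. Hence $M(W')$ is finite dimensional, a contradiction.
\end{dem}

\begin{lem}
Type {\rm(III)} is not abundant.
\end{lem}

\begin{dem}
Let $m$ be of type (III). Then $\sigma m\not\leadsto m$. By \ref{total}, we have $m\leadsto\sigma m$, and some germ $m\mu$ with $\mu m=1$ lifts. The small endomorphisms of $W$ form a finite dimensional ideal, so $m\mu$ lifts to an idempotent. Its image has a finite dimensional endomorphism ring. Discarding compact summands, we obtain a summand $P$ of $W$, isomorphic to $\g$ in $\cG$, whose endomorphism ring is local and has the small morphisms as its radical. The vector $m$ spans $M(P)$.

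The relation $m\leadsto\sigma m$ gives a morphism $x:P\to\theta P$ whose germ is invertible. So there is a triangle
$$X\to P\xrightarrow{x}\theta P\to X[1]$$
with $X$ compact. Since $\sigma m\not\leadsto m$, we have $\theta^aP\not\cong P$ for all $a\neq0$.

Assume that type (III) is abundant. By \ref{germ}(c), we then obtain infinitely many non-isomorphic summands $P$. Put $n=n_A$. By \ref{basic}(a), (c) and \ref{dual}(b), we may choose $P$ so that there is no non-zero small morphism from $P$ to any of the objects
$$(\theta^aW[j])_\rho\quad(j\leq0),\qquad\theta^aW[1],\qquad\text{where }|a|\leq n+2.$$
For $|a|\leq n+1$ and $j\leq1$, consider the map
$$x^*:\Hom(\theta P,\theta^aP[j])\to\Hom(P,\theta^aP[j]).$$
For $j\leq0$, we may replace the target $\theta^aP[j]$ by $N=(\theta^aP[j])_\rho$. The elements of the kernel factor through $X[1]$, so $x^*$ is injective for all $j\leq1$.

Let $j\leq0$ and let $g:P\to N$ be a morphism which is not a split monomorphism. For every $b:N\to P$, the composition $bg$ is small. By \ref{dual}(a), the germ $gx^{-1}$ lifts to some $g'$. Then $g-g'x$ is small, hence zero. So $x^*$ is surjective unless $P$ is a summand of $N$. This cannot happen for $j<0$: if $d$ is least with $P\in\cL[d]$, then $N\in\cL[d-1]$. For $j=0$, it happens only if $a=0$, and then the cokernel of $x^*$ is $k$.

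Thus, for $j\leq0$ and $|a|\leq n+1$, the space $\Hom(X,\theta^aP[j])$ is $k$ if $a=j=0$ and is zero otherwise. By the triangle above, the same holds for $\Hom(X,\theta^aX[j])$, when $j\leq0$ and $-n-1\leq a\leq n$. For $j\geq1$ and $0\leq a\leq n$, Serre duality gives
$$\Hom(X,\theta^aX[j])\cong D\Hom(X,\theta^{-a-1}X[1-j])=0.$$
Therefore the matrix $(\chi(\theta^iX,\theta^lX))_{0\leq i,l\leq n}$ is triangular with diagonal entries $1$. This is impossible, because $\chi$ has rank at most $n$.
\end{dem}

\section{Piecewise hereditary algebras and Calabi--Yau categories}

Until the proof of Theorem B, we assume that $A$ is connected and $\tau$-bounded, and we keep the notation of section 4. The heart of our $t$-structure is $\cR\cap\cL[1]$. We denote by $\cH$ the category of its compact objects.

\begin{lem}\label{heart}
\begin{itemize}
\item[(a)] $\cH$ is a $\theta$-stable hereditary abelian subcategory of the heart. It has Serre duality, and $D^b(\cH)$ embeds fully in $\cT$.
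\item[(b)] Let $Y\in\cT\cap\cL[1]$. Then $Y_\rho$ lies in the heart, and every morphism from a compact object to $Y_\rho$ factors through a subobject belonging to $\cH$.
\end{itemize}
\end{lem}

\begin{dem}
Let $Y$ be as in (b), let $u\in\cR^c$, and let $Z$ be the fibre of a morphism $f:u\to Y$. By Theorem \ref{key}, $Z_\rho$ is compact. So the cone $F$ of $Z_\rho\to u$ lies in $\cR^c$. The octahedral axiom gives a triangle $Z_\lambda\to F\to Y$, whence $F\in\cH$. The induced morphism $F\to Y_\rho$ has its fibre in $\cL$, so it is a monomorphism in the heart. This proves (b).

If $u$ and $Y$ lie in $\cH$, then $Z_\rho$ and $Z_\lambda[1]$ are the kernel and the cokernel of $f$. So $\cH$ is an abelian subcategory, clearly closed under extensions. By \ref{basic}(b), we have $\Hom(\cH,\cH[j])=0$ for $j\geq2$. Hence $\cH$ is hereditary and the realisation functor $D^b(\cH)\to\cT$ is fully faithful. The Serre functor of $\cT$ restricts to its image.
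\end{dem}

The truncations $Y_\rho$ need not all be compact for an arbitrary $G$, so we now make a choice. Take $G=G_1\oplus\cdots\oplus G_s$ with the $G_i$ indecomposable and $s$ as small as possible. Put
$$d_{ij}=\sup\{d\mid\Hom(\theta^nG_i,G_j[d])\neq0\text{ for some }n\in\ZZ\}\in\ZZ\cup\{-\infty\}.$$
Among all choices with this value of $s$, we take one which minimises $\sum_{i,j}\max(d_{ij},1)$.

\begin{prop}\label{nottube}
Some connected component of $\cH$ is not a tube.
\end{prop}

\begin{dem}
Assume the contrary. If $Y_\rho$ were compact for every $Y\in\cT$, then $\cH$ would be the heart of a bounded $t$-structure on $\cT$. Then $\cT=D^b(\cH)$ would be the derived category of a tube, which is impossible. So, by \ref{basic}(a), there exists $Y\in\cT$ such that $W=Y_\rho$ is not compact while $(Y[-1])_\rho$ is. By \ref{basic}(b), we may assume that $Y\in\cL[1]$.

Consider the simple objects of $\cH$ which embed in $W$. Those lying in homogeneous tubes receive a non-zero morphism from $G$. They are finite in number, because $\Hom(G,W)$ is finite dimensional. There are at most $n_A$ non-homogeneous tubes, since they contain pairwise orthogonal exceptional objects. By \ref{basic}(d), the subobjects of $W$ in $\cH$ therefore have socles of bounded length. By \ref{heart}(b), there is no largest such subobject, as $W$ is not compact. So some tube $\cK$ contains uniserial subobjects $F$ of $W$ of unbounded length.

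Let $G_j\notin D^b(\cK)$. The almost split sequences of $\cK$ give Auslander--Reiten triangles in $\cT$. Hence, for each $d$, the function $F\mapsto\dim\Hom(G_j,F[d])$ is additive on these sequences. It is then the sum of its values on the composition factors of $F$. Thus, if it is bounded on the above uniserial subobjects, it vanishes on $\cK$. We claim that
\begin{equation}\label{high}
\Hom(G_j,\cK[d])=0\quad\text{for all }d\leq1.
\end{equation}
This is clear for $d<0$. For $d=0$, it follows from $\Hom(G_j,F)\subseteq\Hom(G_j,W)$. For $d=1$, apply \ref{heart}(b) to the cone of $F\to Y$, whose truncation is $W/F$. Any morphism $G_j\to W/F$ factors through $\cH$, hence through a sum of objects in tubes other than $\cK$. So its composition with $W/F\to F[1]$ vanishes. Therefore $\Hom(G_j,F[1])$ embeds in the finite dimensional space $\Hom(G_j,W[1])$, and the claim follows.

Since $\cK\subseteq\cR\cap\cL[1]$, some $G_i$ has a non-zero morphism to $\cK$. By (\ref{high}), $G_i$ lies in $D^b(\cK)$, and hence in $\cK$. The $\theta$-orbit of a simple object generates $D^b(\cK)$. So, by the minimality of $s$, no other $G_j$ lies in $D^b(\cK)$. Now $\cT$ is connected and differs from $D^b(\cK)$. By Serre duality, some $G_j$ with $j\neq i$ has a non-zero morphism to a shift of $\cK$. By (\ref{high}) and additivity, $d_{ji}\geq2$ for this $j$. By (\ref{high}) and Serre duality, $d_{il}\leq-1$ for all $l\neq i$.

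Replace $G_i$ by $G_i[1]$. For $l\neq i$, this lowers $d_{li}$ by one and raises $d_{il}$ by one. So $\sum\max(d_{ij},1)$ strictly decreases, contrary to our choice.
\end{dem}

\noindent{\bf Proof of Theorem B.}
Assume that $A$ is $\tau$-bounded, and let $\cK$ be a component of $\cH$ which is not a tube. Then $\cK$ is $\theta$-stable and satisfies the hypotheses of \ref{vR}. It is not derived equivalent to a tube. Indeed, the simple objects of that tube would form one $\theta$-orbit, so they would lie in a single shift of $\cK$, and $\cK$ would be a shift of the tube.

Hence $D^b(\cK)$ is the derived category of an acyclic quiver or of a weighted projective curve. Its embedding in $\cT$ has both adjoints, and its image is stable under the Serre functor. It is therefore a direct factor of $\cT$, and so $\cT=D^b(\cK)$. Dynkin quivers are excluded, because for them a power of $\tau$ is a non-zero shift.

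Conversely, $\tau$ preserves $\coh\mathbb X$ for a weighted projective curve $\mathbb X$. For a non-Dynkin quiver, it preserves the heart formed by the preinjective modules shifted by $[-1]$, the postprojective modules and the regular modules. In both cases $A$ is $\tau$-bounded.

Finally, suppose that the $q$-th power of the Serre functor is isomorphic to $[q]$, for some $q\geq1$. Then $\tau^q$ is isomorphic to the identity, so $A$ is $\tau$-bounded. The quiver case cannot occur, since postprojective modules are not $\tau$-periodic. Thus $\cT\simeq D^b(\coh\mathbb X)$, and the canonical sheaf of $\mathbb X$ has degree zero. So $\mathbb X$ is an elliptic curve, or a weighted projective line of type $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, see also \cite{R1}. If $q=1$, then $\cT$ has no exceptional object, and $\mathbb X$ is an elliptic curve.\hfill$\Box$\\

\noindent{\bf Proof of Theorem A.}
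Theorem B shows that (b) implies (a). The converse follows from it too, because a connected piecewise hereditary algebra is derived equivalent to an acyclic quiver or a weighted projective line \cite{H2}.

By \cite{H1}, $\cT$ is equivalent to the stable category of $\md\widehat A$, in a way which extends the embedding of $\md A$. The simple $\widehat A$-modules are the $\nu^iS$, where $i\in\ZZ$, $S$ is a simple $A$-module and $\nu$ is the Nakayama functor. On the stable category, $\nu=\tau[2]$. Let $S,S'$ be simple $A$-modules. Then $\nu^iS'$ occurs in the top of the $\widehat A$-module $\tau^nS$ if and only if $\Hom_\cT(\tau^nS,\tau^iS'[2i])\neq0$. If (b) holds, this bounds $|i|$ independently of $n$, which gives (c).

Conversely, if (c) holds, then all the $\tau^nS$ are iterated extensions of objects from one finite set. So their cohomology lies in a fixed interval. Since the simple $A$-modules generate $\cT$, we get (b).\hfill$\Box$\\

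\begin{rem}
\begin{itemize}
\item[a)] Smoothness cannot be dropped from Theorem B. The perfect complexes on a nodal plane cubic form a proper Calabi--Yau category of dimension one, which is not the derived category of an elliptic curve.
\item[b)] Admissible subcategories of derived categories of smooth projective varieties are smooth and proper. Hence Theorem B(i) answers the question of \cite{Ku} in dimension one.
\item[c)] Characteristic zero is used in an essential way in the proof of \ref{laurent}, and we do not know whether the theorems hold in positive characteristic. Nor do we know whether the bound in (b) may be replaced by sublinear growth in $n$, that is, by the condition that both Serre dimensions of \cite{EL} equal one.
\end{itemize}
\end{rem}

\end{document}
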